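\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newcommand{\rmq}{\medskip\noindent\textbf{Remark: }}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\kh}{\mathfrak{h}}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\epsilon}

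\begin{document}
\title{The Frobenius fibration and the size of isogeny classes of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{center}\textbf{Abstract:}\end{center}
We treat the map sending a principally polarized abelian variety over $\F_q$ to its Weil polynomial as an arithmetic form of the Hitchin fibration for groups. We prove that every isogeny class of dimension $g$ contains $O(q^{g(g+1)/4+\eps})$ principally polarized varieties, uniformly in the field and in the class. We find the exponential rate at which a fixed class grows over extension fields, for every Newton polygon and every endomorphism algebra. This answers a question of Shankar and Tsimerman. We also show that the proportion of non-simple varieties is $q^{-(g-1)/2+o(1)}$.

\begin{center}\textbf{R\'esum\'e:}\end{center}
Nous majorons uniform\'ement le nombre de vari\'et\'es ab\'eliennes principalement polaris\'ees dans une classe d'isog\'enie sur un corps fini. Nous calculons son taux de croissance par extension du corps, ainsi que l'exposant de la proportion de vari\'et\'es non simples.

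\section*{Introduction}

In \cite{Bo}, following Frenkel and Ng\^o \cite{FN}, Bouthier realizes the orbital integrals of spherical Hecke functions as fibres of a single map, the Hitchin fibration for groups. His main device is to regard an element of a Cartan double coset as an integral point of Vinberg's semigroup. The characteristic polynomial then varies in an explicit base, the local fibres are measured by the discriminant of the semigroup, and their regular part is homogeneous. Here we apply these ideas to the Frobenius endomorphism of an abelian variety.

Fix $g\geq1$ and put $d=g(g+1)/2$. Let $q=p^n$. The Frobenius $\pi$ of a $g$-dimensional abelian variety over $\F_q$ has characteristic polynomial
\[
f(x)=x^gh(x+q/x),\qquad h(x)=x^g+b_1x^{g-1}+\dots+b_g\in\Z[x],
\]
where the roots of $h$ lie in $[-2\sqrt q,2\sqrt q]$. Thus $b_k\ll q^{k/2}$, and the base of our fibration has $O(q^{d/2})$ points. By Tate's theorem the fibres are the isogeny classes. We write $N(f)$ for the number of isomorphism classes of principally polarized abelian varieties over $\F_q$ with polynomial $f$. The sum of the $N(f)$ has order $q^d$.

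Let $\nu$ be the Newton polygon of $f$. Oort \cite{Oo} has shown that the corresponding Newton stratum is almost a product of a central leaf and an isogeny leaf. We denote their dimensions by $c(\nu)$ and $i(\nu)$. One has $c(\nu)/2+i(\nu)\leq d/2$. Our first theorem says that no fibre is much larger than the average one.

\begin{thm}\label{A}
There is a constant $C=C(g)$ such that, for all $\eps>0$, all $q=p^n$ and all $f$,
\[
\text{(i)}\quad N(f)\ll_{g,\eps}q^{d/2+\eps},\qquad\qquad
\text{(ii)}\quad N(f)\ll_{g,\eps}p^{C}q^{c(\nu)/2+i(\nu)+\eps}.
\]
\end{thm}

For $g=1$, (i) is the classical bound for class numbers. In general the exact size of a fibre is given by the formula of Kottwitz \cite{Ko2}. Achter, Altu\u{g}, Garcia and Gordon \cite{AAGG}, extending work of Gekeler, have turned it into a product of local densities when the endomorphism ring is commutative and either $q=p$ or the variety is ordinary. Ma and Yap \cite{MY} count the varieties over $\F_p$ with a given trace. Howe \cite{Ho2} obtains estimates for certain ordinary classes. Theorem \ref{A} makes no assumption on the class or on the field.

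Now fix a principally polarized variety $A$ over $\F_q$, with Newton polygon $\nu$. Let $N_r(A)$ be the number of principally polarized varieties over $\F_{q^r}$ that are isogenous to $A$ over $\overline{\F}_q$. The isogeny need not respect the polarizations. Let $N^0_r(A)$ count those which also lie on the central leaf of $A$, that is, whose polarized $p$-divisible group is geometrically isomorphic to that of $A$. Shankar and Tsimerman \cite[\S3]{ST} conjectured that the growth of an isogeny class can be read from Oort's foliation, a central leaf contributing half of its dimension. The result is as follows.

\begin{thm}\label{B}
For every $A$, as $r\to\infty$,
\[
N_r(A)\leq q^{r(c(\nu)/2+i(\nu)+o(1))},\qquad N^0_r(A)\leq q^{r(c(\nu)/2+o(1))}.
\]
There is an integer $r_0\geq1$ such that both are equalities when $r$ runs over the multiples of $r_0$.
\end{thm}

We do not claim the equalities for all $r$. The earlier results known to us concern geometrically simple ordinary varieties \cite{ST}, almost ordinary varieties \cite{OS}, varieties with real multiplication \cite{BF}, and the product of an ordinary and a supersingular elliptic curve \cite{Fu}.

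Since Theorem \ref{A} is uniform, it transfers counting problems from the moduli space to the base. Our main example is the following.

\begin{thm}\label{C}
Let $g\geq2$. As $q\to\infty$, the number of principally polarized abelian varieties of dimension $g$ over $\F_q$ that are not simple over $\F_q$ is $q^{d-(g-1)/2+o(1)}$.
\end{thm}

For $g=2$ this is due to Achter and Howe \cite{AH}, with powers of $\log q$ in place of $q^{o(1)}$. For larger $g$, the large sieve of Kowalski \cite{Kow} saves a power of $q$ whose exponent tends to zero as $g$ grows.

The main local result is a bound for twisted orbital integrals on the semigroup, at regular and singular elements alike, with a constant independent of the prime. The general bounds of \cite{ShT} lose a power of the prime, which we cannot afford. Bounds without such a loss were obtained by Yun \cite{Yun} for regular elements of $\mathfrak{gl}_n$.

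The paper is organized as follows. Section 1 recalls the semigroup and the facts we need on Newton strata. Section 2 writes a fibre in terms of local masses. In Section 3 we state two local estimates and deduce all the upper bounds. These estimates are proved in Section 4. Section 5 contains a conjugation lemma for the regular locus, which gives the lower bounds. The appendix establishes the convergence of a complex integral used in Section 4.

\section{Recollections on the symplectic semigroup}

Implied constants may always depend on $g$, and on $\eps$ when it occurs. The absolute value of $\Q_\ell$ is extended to its algebraic extensions. We write $\Q_{\ell^n}$ for the unramified extension of degree $n$, $\breve\Q_\ell$ for the completed maximal unramified extension, and $\sigma$ for the Frobenius automorphism.

\subsection{Local data and their masses}
Let $G=\Sp_{2g}$ over $\Z$, defined by an antidiagonal form, and let $\kg$ be its Lie algebra. Write $x^*$ for the adjoint of a matrix $x$. The semigroup is the scheme of matrices for which $xx^*=x^*x$ is a scalar, called the multiplier. Let $V^e$ be its fibre with multiplier $e$. The set $V^p(\Z_{p^n})$ is the Cartan double coset of the minuscule coweight, so $V^p$ plays the part of the scheme $V_G^\lambda$ of \cite{Bo}.

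For $x\in G$ over a valued field, with rows $x^{(1)},\dots,x^{(2g)}$, let $\|x\|$ be the largest absolute value of an entry. Put
\[
\|x\|_\rho=\prod_{k=1}^g\|\wedge^kx\|,\qquad \Delta(x)=\prod_{k=1}^g\|x^{(1)}\wedge\dots\wedge x^{(k)}\|.
\]
Let $\rho(z)=z_1^gz_2^{g-1}\cdots z_g$ be the half-sum of the positive roots. In the non-archimedean case, for $z$ diagonal,
\begin{equation}\label{norms}
\Delta(zx)=|\rho(z)|\Delta(x),\qquad \Delta(x)\leq\|x\|_\rho\leq\|x\|^d,\qquad\|x^{-1}\|=\|x\|.
\end{equation}

\begin{defi}
A datum of degree $n$ and multiplier $e\in\Q_\ell^\times$ is a symplectic space $(E,\psi)$ of dimension $2g$ over $\Q_{\ell^n}$, with a $\sigma$-linear bijection $F$, such that $\psi(Fx,Fy)=e\,\sigma\psi(x,y)$ and $\g=F^n$ is semisimple. For $T\geq1$, we write $Y_T$ for the set of self-dual lattices on which $F$ has norm at most $T|e|^{1/2}$.
\end{defi}

We write $Y$ for the set of self-dual $F$-stable lattices. Thus $Y=Y_1$ if $e$ is a unit, and $Y=Y_{\sqrt p}$ if $\ell=e=p$. In the second case $Y$ is the set of self-dual Dieudonn\'e lattices. The discriminant of the datum is
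\[
D(\g)=\prod_{\alpha(\g)\neq1}(1-\alpha(\g)),
\]
where $\alpha$ runs over the roots of $G$.

Let $I$ be the automorphism group of the datum. It is a $\Q_\ell$-form of the centralizer of $\g$ in $\Sp(E)$. The form $\tr(XX')$ on $\Lie I$ is non-degenerate, and we denote by $\disc(\kh)$ its Gram determinant on a lattice $\kh$. We use the Haar measure on $I(\Q_\ell)$ whose tangent measure gives $\kh$ the volume $|\disc(\kh)|^{1/2}$. If $I(\Q_\ell)$ acts on a set $Z$ with compact open stabilizers, the \emph{mass} of $Z$ is
\[
m(Z)=\sum_{y\in I(\Q_\ell)\backslash Z}\vol(I_y)^{-1}.
\]
Double counting gives the following principle. Suppose that an invariant relation links each element of $Z$ to at least one element of $Z'$, and each element of $Z'$ to at most $B$ elements of $Z$. Then
\begin{equation}\label{double}
m(Z)\leq B\,m(Z').
\end{equation}

\subsection{Newton strata}
Consider a datum with $\ell=e=p$ and $Y\neq\emptyset$. We identify its Newton polygon with a dominant rational coweight $\nu$. Then $c(\nu)=\langle2\rho,\nu\rangle$. The self-dual Dieudonn\'e lattices over $\breve\Z_p$ are the points of a Rapoport--Zink space, whose perfection is a closed subscheme of the Witt vector affine Grassmannian. Its dimension is
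\[
i(\nu)=\tfrac12\bigl(d-c(\nu)-\mathrm{def}(\nu)\bigr),
\]
where $\mathrm{def}(\nu)\geq0$ is the defect; see \cite{Vi} and \cite[\S3]{Zh}.

We also use the bound of Lau, Nicole and Vasiu \cite{LNV} for the minimal height. It implies that every Dieudonn\'e lattice $\Lambda$ of rank $2g$ over $\breve\Z_p$ satisfies $\Lambda\subset\Lambda_{\min}\subset p^{-g}\Lambda$ for some minimal lattice $\Lambda_{\min}$. We only need to know that a minimal lattice is a direct sum of lattices $\Lambda'$ satisfying $F^u\Lambda'=p^v\Lambda'$, with $1\leq u\leq2g$.

\section{The Frobenius fibration}

Let $A$ be an abelian variety over $\F_q$ with polynomial $f$, and choose any polarization. Write $\Q[\pi]=\prod K_j$. Each $K_j$ is either totally real, or a CM field with real subfield $K_j^+$. Let $I$ be the $\Q$-group of elements $u\in\End^0(A)$ with $uu^*=1$, for the Rosati involution. It is a product of restrictions of scalars of unitary groups, for the CM fields, and of forms of symplectic groups, for the real fields. The group $I(\R)$ is compact.

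For $\ell\neq p$ the Tate module gives a datum of degree $1$ and multiplier $q$. The Dieudonn\'e module gives a datum of degree $n$ and multiplier $p$. By Tate's theorem their automorphism groups are the $I_{\Q_\ell}$. They all have the same discriminant $D\in\Z[1/p]$. We have $|D|_\infty\ll1$, and the numerator of $D$ is at most $q^{O(1)}$.

The group $H^1(\Q_\ell,I)$ is a product of copies of $\{\pm1\}$, indexed by the places of the $K_j^+$ above $\ell$ that do not split in $K_j$. It has at most $2^g$ elements. A class $\xi_\ell$ twists the form $\psi$, and we write $m_\ell(\xi_\ell)$ for the mass of the set $Y$ of the twisted datum. For $\ell\neq p$, every datum of degree $1$, multiplier $q$ and polynomial $f$ arises in this way. A family $\xi\in\bigoplus_\ell H^1(\Q_\ell,I)$ is \emph{coherent} if, for each CM field $K_j$, the product of the signs attached to $K_j$ is $1$.

Let $\cB$ be a set of primes whose product is at most $q^{O(1)}$, and which contains $2$, $p$ and the divisors of the numerator of $D$. Note that $C^{|\cB|}\ll q^\eps$ for each fixed $C$. We write $X\approx X'$ if $q^{-\eps}X'\ll X\ll q^\eps X'$ for every $\eps>0$.

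\begin{prop}\label{product}
For $\ell\notin\cB$ there is exactly one class with $m_\ell(\xi_\ell)\neq0$. Summing over the coherent families which take these values outside $\cB$, we have
\[
N(f)\approx\sum_\xi\prod_{\ell\in\cB}m_\ell(\xi_\ell).
\]
The same formula counts the varieties on a given central leaf, if at $p$ we keep only the lattices of the corresponding geometric isomorphism class.
\end{prop}

\begin{proof}
This is a form of the counting formula of \cite{Ko2}. The automorphism group of a polarized variety has order $O(1)$, so we may weight each variety by the inverse of this order.

Up to quasi-isogenies that preserve them, the rational polarizations of $A$ are classified by the kernel of $H^1(\Q,I)\to H^1(\R,I)$. By the Hasse principle for hermitian forms and \cite[Prop.~2.6]{Ko1}, this kernel is the set of coherent families. Let $I^\xi$ be the group attached to $\xi$. The principally polarized varieties in the class $\xi$ form the quotient of the restricted product of the sets $Y$ by $I^\xi(\Q)$.

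Let $L(s)=\prod\zeta_{K_j}(s)/\zeta_{K_j^+}(s)$, the product being over the CM fields. This is the $L$-function of the character group of $I^\xi$. The trace form is defined over $\Q$. By the product formula, our local measures, with the convergence factors $L_\ell(1)$, therefore define the Tamagawa measure. The weighted number of varieties in the class $\xi$ is thus
\[
\frac{\tau(I^\xi)\,L(1)}{\vol I^\xi(\R)}\prod_\ell L_\ell(1)^{-1}m_\ell(\xi_\ell).
\]
The Tamagawa number $\tau(I^\xi)$ is $2^t$, where $t$ is the number of CM fields. The real volume takes finitely many values. The $K_j$ have discriminant at most $q^{O(1)}$, so $L(1)\approx1$ by the Brauer--Siegel theorem. Also $L_\ell(1)\asymp1$ for every $\ell$.

If $\ell\notin\cB$, distinct eigenvalues of $\pi$ remain distinct modulo $\ell$, so $\Z_\ell[\pi]$ is \'etale. An element of $Y$ is then a sum of unimodular hermitian and alternating modules over unramified rings. Such modules exist and are determined by their ranks. Hence exactly one class contributes, and it has a single orbit, with hyperspecial stabilizer. Its mass is
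\[
\ell^{\dim I}/|I(\F_\ell)|=L_\ell(1)\bigl(1+O(\ell^{-2})\bigr).
\]
The proposition follows. The argument is unchanged if we restrict the lattices at $p$.
\end{proof}

\section{Statement of the local estimates}

\begin{prop}\label{bounded}
For each $n$ there are constants $C_n,A_n$, depending only on $g$ and $n$, such that for every prime $\ell$, every datum of degree $n$ and every $T\geq1$,
\[
|D(\g)|_\ell^{1/2}\,m(Y_T)\leq C_n\,T^{nd}\,(1+\log_\ell T)^{A_n}.
\]
\end{prop}

\begin{prop}\label{large}
Consider data of degree $n$ with $\ell=e=p$ and Newton polygon $\nu$, and let $q=p^n$.
\begin{enumerate}
\item There is a constant $C=C(g)$ such that $|D(\g)|_p^{1/2}m(Y)\leq p^Cq^{c(\nu)/2+i(\nu)}$.
\item Fix a self-dual Dieudonn\'e lattice $\Lambda_0$ over a finite field. Let $Y^0\subset Y$ consist of the lattices geometrically isomorphic to $\Lambda_0$. Then $|D(\g)|_p^{1/2}m(Y^0)\ll_{\Lambda_0}q^{c(\nu)/2}$.
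\end{enumerate}
\end{prop}

Both are proved in Section \ref{local}.

\begin{lem}\label{deduce}
Theorem \ref{A} and the upper bounds in Theorems \ref{B} and \ref{C} follow from Propositions \ref{bounded} and \ref{large}.
\end{lem}

\begin{proof}
For $\ell\neq p$, Proposition \ref{bounded} with $n=T=1$ gives $m_\ell(\xi_\ell)\leq C_1|D|_\ell^{-1/2}$. The product formula gives
\[
\prod_{\ell\neq p}|D|_\ell^{-1/2}=|D|_\infty^{1/2}|D|_p^{1/2}\ll|D|_p^{1/2}.
\]
By Proposition \ref{product},
\begin{equation}\label{reduce}
N(f)\ll q^\eps\max_{\xi_p}|D|_p^{1/2}m_p(\xi_p).
\end{equation}
Proposition \ref{large} now gives (ii). If $n\geq C/\eps$, then $p^C\leq q^\eps$, and (i) follows from (ii). For the finitely many other $n$, we use Proposition \ref{bounded} with $T=\sqrt p$, for which $T^{nd}=q^{d/2}$. This proves Theorem \ref{A}.

Let $\pi_j$ be the Frobenius eigenvalues of $A$. A variety over $\F_{q^r}$ that is geometrically isogenous to $A$ has eigenvalues $\zeta_j\pi_j^r$, where the $\zeta_j$ are roots of unity of bounded degree. So only $O(1)$ polynomials occur. The upper bounds of Theorem \ref{B} follow from (ii), and from the analogue of \eqref{reduce} for $Y^0$.

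If a variety is not simple, its polynomial $h$ is a product of two polynomials of the same kind, of degrees $k$ and $g-k$ with $0<k<g$. The number of such products is
\begin{equation}\label{reducible}
\ll q^{k(k+1)/4+(g-k)(g-k+1)/4}=q^{d/2-k(g-k)/2}.
\end{equation}
Since $k(g-k)\geq g-1$, (i) gives the upper bound of Theorem \ref{C}.
\end{proof}

\rmq The same argument shows that $O(q^{d-g+1/2+\eps})$ principally polarized varieties have a given number $h(q+1)$ of rational points. Indeed, the coefficients $b_g,\dots,b_2$ are successively determined modulo $q+1$, and then $b_1$ is determined. The exponent is optimal, because only $O(q^{g-1/2})$ orders can occur.

\section{The local upper bound}\label{local}

In the first three subsections $n$ is fixed, and constants may depend on it. They never depend on $\ell$ or on the datum.

\subsection{Reduction to a parabolic subgroup}
Choose a symplectic basis and write $F=\delta\sigma$, with $\delta\in V^e(\Q_{\ell^n})$. Let $\tilde X$ be the orbit of $\delta$ under the action $k^{-1}\delta\sigma(k)$ of $\Res_{\Q_{\ell^n}/\Q_\ell}G$. The stabilizer of $\delta$ is $I$. The trace forms determine, up to sign, an invariant volume form on $\tilde X$ over an algebraic closure. Let $\omega$ be this form multiplied by $D(\g)^{1/2}$. The self-dual lattices form the set $G(\Q_{\ell^n})/G(\Z_{\ell^n})$, and $\vol G(\Z_{\ell^n})\asymp1$. Hence
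\begin{equation}\label{integral}
|D(\g)|^{1/2}m(Y_T)\ll\int_{x\in\tilde X(\Q_\ell),\ \|x\|\leq T|e|^{1/2}}|\omega|.
\end{equation}

Let $L$ be the extension of $\Q_{\ell^n}$ generated by $\sqrt e$ and the eigenvalues of $\g$. Its degree is $O(1)$. Let $X\subset G_L$ be the conjugacy class of $\g/\sqrt e^{\,n}$. The coordinates $x_j=\sigma^{j-1}(x)/\sqrt e$ give
\[
\tilde X_L=\{(x_1,\dots,x_n)\in G^n: x_1\cdots x_n\in X\}.
\]
On the domain of integration in \eqref{integral} we have $\|x_j\|\leq T$ for all $j$.

Choose a standard parabolic subgroup $P=MU$ with $M=\prod\GL_{m_j}\times\Sp_{2a}$. Here the linear factors correspond to the pairs of mutually inverse eigenvalues of $X$ other than $\pm1$, and $\Sp_{2a}$ corresponds to the eigenvalues $\pm1$. Then $X$ contains an element $z\iota$, where $z$ is central in $\prod\GL_{m_j}$ and $\iota\in\Sp_{2a}$ is diagonal with $\iota^2=1$. Its centralizer is the centralizer of $\iota$ in $M$. Let $\mathcal C$ be the class of $\iota$ in $\Sp_{2a}$, and put
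\[
\cU=\mathcal C\times U\times G^{n-1},\qquad\Omega=dm\wedge du\wedge dy_2\wedge\dots\wedge dy_n,
\]
a product of invariant forms. The pair $(\cU,\Omega)$ is defined over $\Q$, does not depend on $z$, and ranges over a finite list.

Let $\bar U$ be the opposite unipotent radical, and let $w\in G(\Z)$ represent an element of the Weyl group. Define $\phi_w:\bar U\times\cU\to\tilde X_L$ by
\[
x_1=k\,zmu\,(y_2\cdots y_n)^{-1}k^{-1},\qquad x_j=ky_jk^{-1}\quad(j\geq2),\qquad\text{where } k=w\bar u.
\]

\begin{lem}\label{chart}
The maps $\phi_w$ are open immersions. Each point of $\tilde X(L)$ lies in the image of some $\phi_w$ with $\bar u\in\bar U(\co_L)$. Moreover
\[
\phi_w^*\omega=\kappa\,\rho(z)\,d\bar u\wedge\Omega,
\]
where $\kappa^2$ belongs to a fixed finite subset of $\Q^\times$.
\end{lem}

\begin{proof}
For $m\in\mathcal C$, the operator $1-\Ad(zm)$ is invertible on $\mathfrak u=\Lie U$. Hence $u'\mapsto u=(zm)^{-1}u'(zm)u'^{-1}$ is an automorphism of the variety $U$, with Jacobian $\pm J$, where $J=\det(1-\Ad(zm)^{-1}|\mathfrak u)$. It follows that conjugation gives an isomorphism $G\times^P(z\mathcal CU)\to X$. The translates $w\bar U$ cover $G/P$ over $\Z$, and $(G/P)(L)=(G/P)(\co_L)$. This proves the first two assertions.

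In the coordinates $(x_1\cdots x_n,x_2,\dots,x_n)$, the invariant form of $\tilde X$ is the product of the invariant form of $X$ and the forms $dx_j$. The invariant form of $X$ is a multiple of $d\bar u\wedge du'\wedge dm$. The constants involved depend only on $M$ and $\iota$. Finally $\det(\Ad(zm)|\mathfrak u)=\rho(z)^2$. Pairing opposite roots, we get
\[
D(\g)=\pm2^{\dim\mathcal C}\rho(z)^2J^2.
\]
The factor $J$ in $D(\g)^{1/2}$ turns $du'$ into $du$.
\end{proof}

\subsection{Two lemmas on volumes}
The first lemma is a variant of the estimate of Serre and Oesterl\'e \cite{Oe}. It bounds a volume over $\Q_\ell$ by means of coordinates that are only defined over $L$.

\begin{lem}\label{crofton}
Let $[L:\Q_\ell]\leq B$. Let $Z$ be a smooth closed subvariety, of pure dimension $k$, of an affine space of dimension at most $B$ over $\Q_\ell$, defined by equations of degree at most $B$. Let $\varphi_1,\dots,\varphi_k$ be quotients of polynomials of degree at most $B$ with coefficients in $L$. Then the integral of $|d\varphi_1\wedge\dots\wedge d\varphi_k|$ over the points of $Z(\Q_\ell)$ where all the $\varphi_j$ are defined and lie in $\co_L$ is $O_B(1)$.
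\end{lem}

\begin{proof}
Write $\varphi_j=\sum_a\varphi_{ja}\beta_a$ in a $\Z_\ell$-basis $(\beta_a)$ of $\co_L$. The $\varphi_{ja}$ are rational functions over $\Q_\ell$ of bounded degree, and they take values in $\Z_\ell$ on our domain. The integrand is at most the sum of the densities $|d\varphi_{1a_1}\wedge\dots\wedge d\varphi_{ka_k}|$. By change of variables, the integral of such a density is at most the integral over $\Z_\ell^k$ of the number of non-degenerate preimages. B\'ezout's theorem bounds that number.
\end{proof}

Define two functions on $\cU$, over any valued field:
\[
H=\Delta\bigl(mu\,y_n^{-1}\cdots y_2^{-1}\bigr)\prod_{j\geq2}\|y_j\|_\rho,\qquad R=\max(\|m\|,\|u\|,\|y_2\|,\dots,\|y_n\|).
\]
The next lemma says that $\Omega/H$ has at most logarithmic poles. The use of a resolution to compare integrals over different local fields goes back to Igusa and Denef; see \cite{De}.

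\begin{lem}\label{log}
Let $k=\dim\cU$ and let $L/\Q_\ell$ have bounded degree. Then $\cU(L)$ is covered by $O(1)$ open sets with the following properties. On each set there are rational functions $t_1,\dots,t_k$ of bounded degree, with values in $\co_L$, and an integer $k'\leq k$, such that
\[
|\Omega|\ll H\,\frac{|dt_1\wedge\dots\wedge dt_k|}{|t_1\cdots t_{k'}|},\qquad |t_j|\gg R^{-1}\quad(j\leq k').
\]
\end{lem}

\begin{proof}
The function $R$, and each factor of $H$, is the norm of a nowhere vanishing vector of regular functions on $\cU$. By Hironaka's theorem, $\cU$ has a smooth projective compactification over $\Q$, with strict normal crossings boundary, on which the fractional ideals generated by these vectors are invertible.

Cover the compactification by finitely many affine charts with \'etale coordinates $t_j$, on which the boundary is $t_1\cdots t_{k'}=0$. Locally, up to units,
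\begin{equation}\label{monomial}
|\Omega|=\prod_{j\leq k'}|t_j|^{-b_j}\,|dt|,\qquad H=\prod_{j\leq k'}|t_j|^{-a_j},\qquad R=\prod_{j\leq k'}|t_j|^{-r_j}.
\end{equation}
We have $r_j\geq1$, because the matrix entries embed $\cU$ as a closed subvariety of an affine space. By Proposition \ref{complex} of the appendix, $H^{-1}R^{-\eps}|\Omega|$ is integrable over $\cU(\C)$ for every $\eps>0$. Hence $a_j+\eps r_j-b_j>-1$ for every $\eps>0$, that is, $b_j\leq a_j+1$.

All these data spread out over $\Z[1/N]$ for some $N$. If $\ell\nmid N$, each point of $\cU(L)$ extends to an $\co_L$-point of one of the charts, and \eqref{monomial} holds exactly there. The lemma follows for these $\ell$. If $\ell\mid N$, only finitely many fields $L$ occur. We then cover the compact set of $L$-points of the compactification by finitely many small coordinate neighbourhoods, on which \eqref{monomial} holds up to constants.
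\end{proof}

\subsection{End of the proof of Proposition \ref{bounded}}
Cut the domain of \eqref{integral} into $O(1)$ pieces, according to Lemmas \ref{chart} and \ref{log}. Conjugation by an element of $G(\co_L)$ preserves norms. So \eqref{norms} gives, on each piece,
\[
|\rho(z)|\,H=\Delta\bigl(zmu\,(y_2\cdots y_n)^{-1}\bigr)\prod_{j\geq2}\|y_j\|_\rho\leq T^{nd}.
\]
We also have $\|zmu\|\leq T^n$. The same bound holds for the block diagonal part $zm$ and for its inverse. Hence $\|m\|\leq T^n$ and $\|u\|\leq T^{2n}$, so that $R\leq T^{2n}$.

It follows that each $|t_j|$ with $j\leq k'$ takes $O(1+\log_\ell T)$ values. Cut further according to these values. Choose $\tau_j\in L$ with $|\tau_j|=|t_j|$ for $j\leq k'$, and put $\tau_j=1$ for $j>k'$. Then
\[
|\omega|\ll T^{nd}\,\bigl|d\bar u\wedge d(t_1/\tau_1)\wedge\dots\wedge d(t_k/\tau_k)\bigr|.
\]
The coordinates of $\bar u$ and the functions $t_j/\tau_j$ take values in $\co_L$.

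Let $Z\subset\Res_{L/\Q_\ell}(\bar U\times\cU)_L$ be the inverse image under $\phi_w$ of the closed subvariety $\tilde X\subset\Res_{L/\Q_\ell}\tilde X_L$. It is isomorphic to an open subvariety of $\tilde X$. It is defined by equations of bounded degree, and only their coefficients depend on the datum. The zeros of the denominators of the $t_j$ form a set of measure zero in $Z(\Q_\ell)$. By Lemma \ref{crofton}, each piece contributes $O(T^{nd})$. There are $O((1+\log_\ell T)^k)$ pieces, and the proposition follows.\qed

\subsection{The case of large degree}
We now prove Proposition \ref{large}, by comparison with a datum of bounded degree. For fixed $p$, twisted orbital integrals of large degree were related to points of Rapoport--Zink spaces by Zhou and Zhu \cite{ZZ}.

We may assume that $Y\neq\emptyset$. Extend $F$ $\sigma$-linearly to $\breve E=E\otimes\breve\Q_p$, and let $\Phi=1\otimes\sigma^n$. Then $F^n=\g\Phi$. We identify the lattices of $E$ with the $\Phi$-stable lattices of $\breve E$. Put $s=(2g)!$, and let $\theta$ be the operator equal to $p^{-sa}F^s$ on the part of slope $a$. It is $\sigma^s$-linear, it satisfies $\psi(\theta x,\theta y)=\sigma^s\psi(x,y)$, and it fixes every minimal lattice. It commutes with $F$, with $\Phi$, and with every automorphism of $(\breve E,F)$.

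For $\Lambda\in Y$, put $\Lambda^+=\sum_{j\in\Z}\theta^j\Lambda$. By the result of \cite{LNV} recalled in Section 1,
\begin{equation}\label{sandwich}
p^g\Lambda\subset(\Lambda^+)^\vee\subset\Lambda\subset\Lambda^+\subset p^{-g}\Lambda.
\end{equation}
The lattice $\Lambda^+$ is stable under $F$, and fixed by $\Phi$ and $\theta$.

Write $n=n'+ks$ with $1\leq n'\leq s$, and put $\Phi'=\Phi\theta^{-k}$. This operator is $\sigma^{n'}$-linear and fixes $\Lambda^+$. Its fixed vectors therefore form a $\Q_{p^{n'}}$-structure $E'$ on $\breve E$. Then $(E',\psi,F)$ is a datum of degree $n'$ with the same group $I$. On the part of slope $a$, its linear operator is $\g'=p^{-ksa}\g$.

For a root with $\langle\alpha,\nu\rangle=0$ we have $\alpha(\g')=\alpha(\g)$. A pair of roots $\pm\alpha$ with $\langle\alpha,\nu\rangle>0$ contributes $p^{n\langle\alpha,\nu\rangle}$ to $|D(\g)|$ and $p^{n'\langle\alpha,\nu\rangle}$ to $|D(\g')|$. Hence
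\begin{equation}\label{discs}
|D(\g)|^{1/2}\leq q^{c(\nu)/2}|D(\g')|^{1/2}.
\end{equation}

\begin{lem}\label{fibre}
At most $p^{O(1)}q^{i(\nu)}$ lattices $\Lambda\in Y$ have a given $\Lambda^+$.
\end{lem}

\begin{proof}
Fix a basis of $\Lambda^+$ over $\Z_{p^n}$. Each $\Lambda$ has a unique basis in Hermite form. This is an upper triangular matrix $B$ with diagonal entries $p^{a_j}$, where $0\leq a_j\leq g$, whose other entries in row $j$ are Witt vectors with zero components from index $a_j$ on. Fix the $a_j$. The matrix $B$ is then described by $O(1)$ coordinates in $\F_q$.

Let $\delta$ and $\Psi$ be the matrices of $F$ and $\psi$. Both $\delta$ and $p^{2g}\Psi$ are integral. Since $\det B$ is fixed, the condition $\Lambda\in Y$ says that $B^{-1}\delta\sigma(B)$ and ${}^tB\Psi B$ are integral. These are congruences modulo $p^{O(1)}$. In Witt coordinates they become polynomial equations of degree at most $p^{O(1)}$.

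The perfection of the variety so defined maps injectively into the perfection of the Rapoport--Zink space. Its dimension is therefore at most $i(\nu)$. By B\'ezout's theorem, the sum of the degrees of its components is at most $p^{O(1)}$. An affine variety of dimension $i$ and degree $b$ has at most $bq^i$ points over $\F_q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
Link $\Lambda\in Y$ to the self-dual lattices $\Lambda'$ of $E'$ such that $(\Lambda^+)^\vee\subset\Lambda'\subset\Lambda^+$. There is at least one, since a maximal integral lattice in a symplectic space is self-dual. By \eqref{sandwich} we have $F\Lambda'\subset\Lambda^+\subset p^{-2g}\Lambda'$. So $\Lambda'$ lies in the set $Y'_T$ of the datum $E'$, with $T=p^{2g+1/2}$.

Given $\Lambda'$, there are at most $p^{O(1)}$ possibilities for $\Lambda^+$, which is a lattice of $E'$ between $\Lambda'$ and $p^{-2g}\Lambda'$. Lemma \ref{fibre}, the principle \eqref{double}, and Proposition \ref{bounded} in degree $n'\leq s$ give
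\[
m(Y)\leq p^{O(1)}q^{i(\nu)}m(Y'_T)\leq p^{O(1)}q^{i(\nu)}|D(\g')|^{-1/2}.
\]
With \eqref{discs}, this proves (1).

For (2), note that $\theta$ permutes the finitely many lattices between $p^g\Lambda_0^+$ and $\Lambda_0^+$ that are defined over the same finite field as $\Lambda_0$. After replacing $s$ by a multiple depending only on $\Lambda_0$, we may assume that $\theta$ fixes $\Lambda_0$. As $\theta$ depends only on the isocrystal, it then fixes every element of $Y^0$. Hence $Y^0\subset Y'_{\sqrt p}$, and we conclude by Proposition \ref{bounded} and \eqref{discs}.
\end{proof}

\section{The conjugation lemma and the lower bounds}

\subsection{The volume of a stabilizer}

\begin{lem}\label{unitary}
Let $\Lambda\in Y$. Let $\mathcal E$ be the ring of endomorphisms of $\Lambda$ that commute with $F$, and let $\kh=\{X\in\mathcal E:X^*=-X\}$. Then $m(Y)\gg|\disc(\kh)|^{-1/2}$.
\end{lem}

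\begin{proof}
The stabilizer of $\Lambda$ is $\{u\in\mathcal E:uu^*=1\}$. If $\ell$ is odd, this equation defines a smooth group scheme over $\Z_\ell$ with Lie algebra $\kh$. It has $O(\ell^{\dim I})$ points over $\F_\ell$, so the stabilizer has volume $O(|\disc(\kh)|^{1/2})$. If $\ell=2$, the elements congruent to $1$ modulo $4$ form a subgroup of bounded index. The Cayley transform identifies it with a subset of $\kh$, with bounded Jacobian, and we get the same bound.
\end{proof}

\subsection{The regular locus}
In \cite{Bo}, the regular part of a fibre is a single orbit, and its size comes from an index computation. We need a version for singular classes. Let $X\subset G$ be a semisimple geometric conjugacy class. Call an integral point $x$ of $X$ \emph{regular} if $1-\Ad(x)$ has rank $\dim X$ modulo $\ell$.

\begin{lem}[Conjugation lemma]\label{conj}
Let $\ell$ be odd and let $X$ be defined over $\Q_\ell$. Assume that its eigenvalues lie in $\breve\Z_\ell^\times$ and are different from $-1$. Then the regular points of $X$ in $G(\breve\Z_\ell)$ form a single non-empty orbit under $G(\breve\Z_\ell)$. This orbit contains a point $x\in G(\Z_\ell)$, and the datum of degree one defined by $x$ satisfies
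\[
m(Y)\gg|D(x)|^{-1/2}.
\]
\end{lem}

\begin{proof}
The class contains a diagonal element $z\in G(\breve\Z_\ell)$ whose centralizer is the Levi factor $M$ of a standard parabolic subgroup $P=MU$. The scheme $\mathcal Y=G\times^PzU$ is smooth over $\breve\Z_\ell$, with generic fibre $X$ and irreducible special fibre. Since $G/P$ is proper, $\mathcal Y(\breve\Z_\ell)$ is the set of points of $X$ in $G(\breve\Z_\ell)$.

Let $G'$ be the centralizer of the reduction $\bar z$. By Richardson's theorem \cite{Ri}, some $\bar u\in U\cap G'$ has a centralizer of dimension $\dim M$ in $G'$. This is also the centralizer of $\bar z\bar u$ in $G$. It is smooth because $\ell$ is odd. So any lift $zu$ is regular.

If $x$ is regular, then $\kg$ surjects modulo $\ell$ onto the tangent space of $\mathcal Y$ at $x$, by a count of dimensions. Hence the orbit map $G\to\mathcal Y$ is smooth, and the reduction of $x$ in $\mathcal Y$ lies in the unique open orbit. By Hensel's lemma, any two regular points are conjugate under $G(\breve\Z_\ell)$. The set of regular points is stable under $\sigma$. By Lang's theorem for $G(\breve\Z_\ell)$, it contains a point $x$ fixed by $\sigma$.

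Now write $\kg$ for $\kg(\Z_\ell)$. Let $\kh$ be the kernel of $1-\Ad(x)$ on $\kg$, and let $\kh^\perp$ be its orthogonal complement in $\kg$. The trace form is unimodular on $\kg$, so
\[
|\disc(\kh)|^{-1}=[\kg:\kh\oplus\kh^\perp].
\]
Regularity says that the image of $1-\Ad(x)$ is saturated. Thus $1-\Ad(x)$ maps $\kg/\kh$ isomorphically onto $\kh^\perp$, and
\[
|D(x)|^{-1}=[\kh^\perp:(1-\Ad(x))\kh^\perp]=[\kg:\kh\oplus\kh^\perp].
\]
We conclude by Lemma \ref{unitary}, applied to the standard lattice.
\end{proof}

\subsection{End of the proof of Theorem \ref{B}}
We may replace $\F_q$ by a finite extension. So we assume that $q$ is a square and that the eigenvalues of $\g=\pi/\sqrt q$ generate a torsion-free group. The fields $K_j$ and the group $I$ are then unchanged over every $\F_{q^r}$. Let $f_r$ be the polynomial of $A$ over $\F_{q^r}$, and let $D_r=D(\g^r)$.

Choose a finite set $\Sigma$ of primes different from $p$ with two properties. First, $\Sigma\cup\{p\}$ contains $2$ and the primes that ramify in some $K_j$. Second, for each CM field $K_j$, some place of $K_j^+$ above $\Sigma$ is inert in $K_j$. Thus any choice of classes outside $\Sigma$, almost all trivial, extends to a coherent family.

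For each $\ell\in\Sigma$ and each $\xi_\ell$, fix a self-dual lattice in the twisted symplectic space. As $\g$ generates a relatively compact subgroup, some power $\g^{r_0}$ fixes all of these finitely many lattices. For $r_0\mid r$, we get $m_\ell(\xi_\ell)\gg_A1$ for all $\ell\in\Sigma$ and all $\xi_\ell$.

At $p$ we take the trivial class. Over $\F_{q^r}$, the set $Y$ is the set of $\F_{q^r}$-points of the Rapoport--Zink space of $A$. After enlarging $r_0$, this space contains a geometrically irreducible subvariety $Z$ of finite type and dimension $i(\nu)$, defined over $\F_{q^{r_0}}$. The set of $u\in I(\Q_p)$ such that $uZ$ meets $Z$ lies in a compact set $\mathcal K$. The orbit of a point $y\in Z(\F_{q^r})$ meets $Z$ in at most $\vol(\mathcal K)/\vol(I_y)$ points. By the Lang--Weil estimate, for large $r$ divisible by $r_0$,
\[
m(Y)\geq|Z(\F_{q^r})|/\vol(\mathcal K)\gg_Aq^{ri(\nu)}.
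\]
The lattice of $A$ itself gives $m(Y^0)\gg_A1$.

At each remaining prime that divides $D_r$, take the class supplied by Lemma \ref{conj} for $\g^r$. At all other primes outside $\Sigma$, take the class singled out by Proposition \ref{product}. Complete these choices to a coherent family at the primes of $\Sigma$. Proposition \ref{product} and the product formula give
\[
N(f_r)\gg_Aq^{r(i(\nu)-\eps)}\prod_{\ell\notin\Sigma\cup\{p\}}|D_r|_\ell^{-1/2}
=q^{r(i(\nu)-\eps)}\,|D_r|_\infty^{1/2}\,|D_r|_p^{1/2}\prod_{\ell\in\Sigma}|D_r|_\ell^{1/2}.
\]
On the central leaf, the same bound holds without the factor $q^{ri(\nu)}$.

Each number $\alpha(\g)\neq1$ is algebraic and is not a root of unity. At a fixed place where it has absolute value $1$, we have $|1-\alpha(\g)^r|\gg_Ar^{-C}$ for some $C=C(A)$. This is elementary at a finite place, and is Baker's theorem \cite[Thm.~3.1]{Ba} at an infinite place. It applies at infinity, on $\Sigma$, and at $p$ to the roots with $\langle\alpha,\nu\rangle=0$. The other roots contribute exactly $q^{rc(\nu)}$ to $|D_r|_p$. Hence
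\[
N(f_r)\geq q^{r(c(\nu)/2+i(\nu)-o(1))},
\]
and likewise $N_r^0(A)\geq q^{r(c(\nu)/2-o(1))}$.\qed

\subsection{End of the proof of Theorem \ref{C}}
Fix $g$ disjoint closed intervals of positive length in $(-2,2)$. Consider the polynomials $h=h_1h_2$, where $h_1=x-a$ and $h_2\in\Z[x]$ is monic of degree $g-1$, such that $h$ has one root in $\sqrt q$ times each interval, with $a$ in the first. Then $|D|_\infty\asymp1$. We let the coefficients vary in a box contained in this region, whose sides have order $q^{1/2}$ for $a$ and $q^{k/2}$ for the $k$-th coefficient of $h_2$. The box has $\asymp q^{d/2-(g-1)/2}$ points. It suffices to show that $N(f)\gg q^{d/2-\eps}$ for a positive proportion of them, since the varieties counted are not simple.

Put $N_j=h_j(2\sqrt q)h_j(-2\sqrt q)\in\Z$. We impose three conditions:
\begin{enumerate}
\item $p\nmid h(0)$;
\item $h_2$ is irreducible;
\item none of $N_1$, $N_2$, $N_1N_2$ is a square times $\pm1$ or $\pm2$.
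\end{enumerate}
The first holds for a proportion at least $1/4-o(1)$. The second holds for a proportion $1-o(1)$, by \eqref{reducible}.

For the third, we use the divisor bound in quadratic fields: an equation $x^2-ry^2=k$ with $rk\neq0$, in which all quantities are at most $q^{O(1)}$, has $O(q^\eps)$ solutions. Since $N_1=a^2-4q$, this excludes $O(q^\eps)$ values of $a$. Next, $N_2=(b+u)^2-4qv^2$, where $b$ is the constant term of $h_2$, and the integers $u,v$ depend only on its other coefficients. Outside a proportion $o(1)$ we have $v\neq0$. Once $a$ and these other coefficients are fixed, only $O(q^\eps)$ values of $b$ are excluded. So the third condition also holds for a proportion $1-o(1)$.

By (1) and Honda--Tate theory, $f$ is the polynomial of an ordinary abelian variety. By (2), the algebra $\Q[\pi]$ is a product $K_1\times K_2$ of two CM fields. Put $\beta=\pi+\bar\pi$ and $S=\Z[\pi,\bar\pi]=\Z[\beta]\oplus\Z[\beta]\pi$. As in \cite{Ho1}, the lattice $S$ is self-dual for the alternating form
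\[
\psi(x,y)=\mathrm{Tr}_{\Q[\pi]/\Q}\frac{x\bar y}{(\pi-\bar\pi)h'(\beta)}.
\]
For $\ell\neq p$, this defines a class $\xi_\ell$ whose set $Y$ contains a lattice with endomorphism ring $S\otimes\Z_\ell$. At $p$ there is only one class. A self-dual Dieudonn\'e lattice is determined by its part of slope zero, which amounts to a lattice over the factor of $S\otimes\Z_p$ where $\pi$ is a unit. The free module of rank one gives an element of $Y$ with endomorphism ring $S\otimes\Z_p$.

The anti-invariant part of $S$ is $(\pi-\bar\pi)\Z[\beta]$. Its Gram determinant is $\pm2^gN_1N_2\disc(h)=\pm2^gq^dD$. Lemma \ref{unitary} therefore gives, for every $\ell$,
\begin{equation}\label{ordinary}
m_\ell(\xi_\ell)\gg|q^dD|_\ell^{-1/2}.
\end{equation}

It remains to make the family coherent. At an odd prime $\ell\neq p$, multiply $\psi$ by a non-square $\eta\in\Z_\ell^\times$. This preserves \eqref{ordinary}. We have $K_j=K_j^+(\sqrt{\beta^2-4q})$, and $N_j$ is the norm of $\beta^2-4q$ from $K_j^+$. So the product of the signs attached to $K_j$ is multiplied by the Hilbert symbol $(\eta,N_j)_\ell=(-1)^{v_\ell(N_j)}$. By (1), $p$ does not divide $N_1N_2$. By (3), the vectors $(v_\ell(N_1),v_\ell(N_2))$, for odd $\ell\neq p$, span $\F_2^2$. Hence changes at no more than two primes give a coherent family. Proposition \ref{product} now yields
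\[
N(f)\gg q^{-\eps}\prod_\ell|q^dD|_\ell^{-1/2}=q^{d/2-\eps}|D|_\infty^{1/2}\gg q^{d/2-\eps}.
\]
This completes the proof.\qed

\rmq This last bound uses Siegel's lower bound for $L(1)$, so its constant is not effective.

\section*{Appendix: A complex integral}

We prove the convergence used in Lemma \ref{log}. Here $|\cdot|$ is the square of the usual absolute value on $\C$, so that $|\Omega|$ is a smooth measure on $\cU(\C)$.

\begin{prop}\label{complex}
For every $\eps>0$, the integral $\int_{\cU(\C)}H^{-1}R^{-\eps}|\Omega|$ is finite.
\end{prop}

\begin{proof}
We may use squared hermitian norms and the corresponding operator norms, which changes $H$ and $R$ by bounded factors. Let $K$ be the compact symplectic group. For $\eta>0$, the function $\Delta^{-1-\eta}$ is the spherical vector of the principal series with parameter $\eta\rho$. Let $\varphi_\eta$ be the associated spherical function, and let $\Xi=\varphi_0$. We use the following classical facts; see \cite[Ch.~4]{GV} for the first three.

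(a) We have $\int_K\Delta(xky)^{-1-\eta}dk=\Delta(x)^{-1-\eta}\varphi_\eta(y)$. Since $\Delta(ky)\geq\|y\|^{-d}$, Harish-Chandra's estimate for $\Xi$ gives, for some $A$,
\[
\varphi_\eta(y)\leq\|y\|^{d\eta}\,\Xi(y)\ll\|y\|^{d\eta}\,\|y\|_\rho^{-1}(1+\log\|y\|)^A.
\]

(b) The integral $\int_{G(\C)}\|y\|_\rho^{-2}\|y\|^{-\eps}dy$ is finite.

(c) The integral $\int_{U(\C)}\Delta(u)^{-1-\eta}du$ is finite, by the theorem of Gindikin and Karpelevich.

(d) The integral $\int_{\mathcal C(\C)}\|m\|_\rho^{-1}\|m\|^{-\eps}dm$ is finite, where $\|m\|_\rho$ is computed in $\Sp_{2a}$. Indeed, $\mathcal C$ is a symmetric space. In the polar coordinates of \cite[Thm.~2.6]{FJ} we have $m=k\exp(2X)\iota k^{-1}$. The Jacobian is a product of hyperbolic sines and cosines of the roots, and is $O(\|\exp(2X)\|_\rho)$.

Let $\eta<\eps/(2d)$, and consider
\[
\int_{\cU(\C)}\Delta\bigl(mu\,y_n^{-1}\cdots y_2^{-1}\bigr)^{-1-\eta}\,\|m\|^{-\eps}\prod_{j\geq2}\|y_j\|_\rho^{-1}\|y_j\|^{-\eps}\,|\Omega|.
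\]
We integrate successively over $y_2,\dots,y_n$. By (a) and (b), each step removes one variable from $\Delta$ and contributes a finite constant. We are left with the integral of $\Delta(mu)^{-1-\eta}\|m\|^{-\eps}$.

Write $m=\bar bk$, with $\bar b\in M$ lower triangular and $k\in K\cap M$. Then $\Delta(mu)=\Delta(m)\Delta(kuk^{-1})$, so the integral over $u$ is finite by (c). The measure on $\mathcal C$ is invariant under conjugation. Averaging over $K\cap\Sp_{2a}$ therefore replaces $\Delta(m)^{-1-\eta}$ by the spherical function $\varphi_\eta(m)$ of $\Sp_{2a}$. The remaining integral is finite by (a) and (d).

Finally, $\Delta(mu\,y_n^{-1}\cdots y_2^{-1})\leq R^{(n+1)d}$. So the integrand above is at least $H^{-1}R^{-n\eps-(n+1)d\eta}$. Since $\eps$ and $\eta$ can be taken arbitrarily small, the proposition follows.
\end{proof}

\end{document}
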